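\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remarks}[equation]{Remarks}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\FF}{\mathbb F}
\newcommand{\ve}{\varepsilon}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\oK}{\overline{\mathcal K}{}}
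\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\be}{\mathbf e}
\newcommand{\bu}{\mathbf u}

\begin{document}

\title{Instanton moduli spaces and S-duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $N=2$ superconformal gauge theory with full hypermultiplets, we show that the Seiberg--Witten geometry obtained by instanton counting at weak coupling continues to an algebraic family over a hyperbolic moduli space (the ``conformal manifold''). For a simple gauge group this space is the quotient of the upper half plane by a lattice in $PSL(2,\mathbb R)$ (the ``S-duality group'').
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the dependence of instanton counting on the coupling constants. In a superconformal gauge theory, instanton counting produces a power series at zero coupling. S-duality predicts that the geometry encoded in this series exists far beyond the range of the series, and that it is invariant under a large discrete group. We prove this for every semisimple gauge group and all matter made of full hypermultiplets, without using a Seiberg--Witten curve. The objects are introduced in \S\S\ref{i:th}--\ref{i:sg} and the results are stated in \S\S\ref{i:main}, \ref{i:one}. Earlier work is discussed in \S\ref{i:prev} (statements) and \S\ref{i:tech} (methods).

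\subsection{Superconformal gauge theories}\label{i:th}
Let $G=\prod_{i\in I}G_i$ be a simply connected semisimple group over $\CC$ of rank $\ell$, with simple factors $G_i$. Let $T$ be a maximal torus, $\h$ its Lie algebra, $W$ the Weyl group, $\Phi$ the set of roots and $\Lambda$ the coroot lattice. Let $Q_i$ be the invariant quadratic form of $G_i$ taking the value $1$ on short coroots.

Let $R$ be a representation of $G$. The pair $(G,R)$ is \emph{superconformal} if
\begin{equation}\label{conf}
\operatorname{tr}_R(a^2)=\operatorname{tr}_\g(a^2)\qquad(a\in\h).
\end{equation}
We assume this throughout. Examples are $(G,\g)$, $SL(n)$ with $2n$ copies of $\CC^n$, affine quiver theories, $E_6$ with four copies of $\CC^{27}$, and
\begin{equation}\label{ex}
\begin{gathered}
(SL(7),\ \textstyle\bigwedge^3\CC^7\oplus(\CC^7)^{\oplus4}),\qquad
(SL(8),\ \bigwedge^3\CC^8\oplus\CC^8),\\
(\operatorname{Spin}(14),\ \CC^{64}\oplus(\CC^{14})^{\oplus4}).
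\end{gathered}
\end{equation}

\subsection{Main geometric object: the prepotential}
The moduli space of framed $G$-bundles on $\PP^1\times\PP^1$ with instanton number $d\in\ZZ_{\ge0}^I$ carries a vector bundle $V_R$, the cohomology of the bundle associated with $R$. It does not extend as a vector bundle to the Uhlenbeck space, which is why \cite{BFN} leaves even the definition of the partition function with matter as a problem. We use instead a smooth partial compactification $\cK^d$ by stable maps, to which $V_R$ does extend. Put
\[
Z=\sum_d q^d\int_{\cK^d}e(V_R),\qquad F=\lim_{\ve_1,\ve_2\to0}\ve_1\ve_2\log Z .
\]
The integrals are equivariant for $T\times\CC^*\times\CC^*$, with parameters $(a,\ve_1,\ve_2)$. The limit exists by Proposition~\ref{log}. With $\gamma(x)=\frac12x^2\log x-\frac34x^2$, the \emph{prepotential} is
\begin{equation}\label{prep}
\cF=F-\sum_iQ_i(a)\log q_i+\sum_{\alpha\in\Phi}\gamma(\alpha(a))-\sum_{w\neq0}\gamma(w(a)),
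\end{equation}
where $w$ runs over the weights of $R$.

\subsection{Main algebraic object: special geometries}\label{i:sg}
Let $B=\operatorname{Spec}\CC[\h]^W$. It has homogeneous coordinates $u_1,\dots,u_\ell$ of degrees $\delta_\kappa\ge2$. The space $\mathfrak m$ of polynomials of degree $2$ on $B$ has dimension $|I|$.

Let $\cN_0$ be the moduli space of principally polarized abelian varieties $A$ of dimension $\ell$ with a basis $dt_1,\dots,dt_\ell$ of holomorphic one-forms. Such objects have no automorphisms, so $\cN_0$ is a smooth quasi-projective variety with a universal family. Let $\nabla$ be the Gauss--Manin connection on $H^1(A,\CC)$ and $\langle\ ,\ \rangle$ the polarization. Its sign is chosen so that $h(x,y)=\sqrt{-1}\langle x,\bar y\rangle$ is positive on holomorphic forms.

\begin{Definition}
A \emph{family of special geometries} over a complex manifold $S$ is a holomorphic map $U\to\cN_0$ such that
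\begin{equation}\label{special}
\nabla_{\partial/\partial u_\kappa}\eta=dt_\kappa,\qquad\text{where }\eta=\sum_\kappa\delta_\kappa u_\kappa\,dt_\kappa .
\end{equation}
Here $U=\{\Delta\neq0\}\subset B\times S$, and locally on $S$ the function $\Delta$ is a homogeneous polynomial in $u$ with holomorphic coefficients which vanishes identically on no fibre. Families which agree on a smaller $U$ are identified. A family is \emph{algebraic} if all these data are algebraic.
\end{Definition}

Condition \eqref{special} says that the periods of $dt_\kappa$ are $\partial p/\partial u_\kappa$, where the $p$ are homogeneous of degree one. We call these $p$, the periods of $\eta$, the \emph{periods} of the geometry. Thus $\sum du_\kappa\wedge dt_\kappa$ makes the abelian scheme over each fibre of $U\to S$ a scale invariant integrable system, as in \cite{DW,Fr}. An \emph{isomorphism} is a $\CC^*$-equivariant automorphism of $B$, depending holomorphically on $S$, which carries one family to the other. The $t_\kappa$ transform as fibre coordinates on $T^*B$.

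On each fibre we have the K\"ahler metric $g=\sum h(dt_\kappa,dt_{\kappa'})\,du_\kappa\,d\bar u_{\kappa'}$ and its potential $K=h(\eta,\eta)$. Note that $K$ is the squared length of the Euler vector field.

\begin{Definition}
A family is \emph{regular} if $K$ and the inverse matrix $g^{-1}$ are locally bounded on $B\times S$.
\end{Definition}

In particular, the singular fibres of the integrable system lie at finite distance. For a tangent vector $v$ to $S$ we put
\begin{equation}\label{marg}
f_v=\tfrac12\langle\eta,\nabla_v\eta\rangle,\qquad \|v\|=\sup_u\,2|f_v|/K .
\end{equation}
For a regular family we have $f_v\in\mathfrak m$ and $\|v\|<\infty$ (\S\S\ref{s:marg}, \ref{s:schwarz}).

\subsection{The main result}\label{i:main}

\begin{Theorem}\label{main}
Let $(G,R)$ be superconformal.

\textup{(1)} After a formal substitution $q_i\mapsto q_i(1+O(q))$, the power series part of $\cF$ converges near a general $a$. For each small $q\in(\CC^*)^I$ there is a regular special geometry $\cG_q$ whose periods on an open subset of $B$ are $2\pi\sqrt{-1}\,w(a)$ and $\partial_\lambda\cF$, for $w\in\Lambda^*$ and $\lambda\in\Lambda$.

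\textup{(2)} The geometries $\cG_q$ belong to an \emph{algebraic} family with exactly $|I|$ moduli. More precisely, there are a smooth quasi-projective variety $\cM$ of dimension $|I|$, a finite \'etale cover $\cM'\to\cM$ and a regular algebraic family over $\cM'$ with the following properties. Two fibres are isomorphic if and only if they lie over the same point of $\cM$. There is a meromorphic map $j$ from a polydisc around $q=0$ to $\cM$, generically a local isomorphism, such that $\cG_q$ is the geometry over $j(q)$ for general $q$.

\textup{(3)} The map $v\mapsto f_v$ identifies each tangent space of $\cM'$ with $\mathfrak m$. No regular algebraic family has more than $|I|$ moduli, so $\cM$ is dense in a whole component of the moduli space.

\textup{(4)} Every regular family over the disc $|\zeta|<1$ satisfies
\[
\|\partial/\partial\zeta\|\le(1-|\zeta|^2)^{-1}.
\]
Hence $\cM$ is Kobayashi hyperbolic, and every regular family over $\CC$ is locally trivial.
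\end{Theorem}

Part (1) provides the starting point, and (2)--(4) are the heart of the matter. Part (4) applies to all regular families, in particular to any extension of ours across the boundary of $\cM$.

\subsection{The main result: one coupling}\label{i:one}
Let $G$ be simple. Then $\cM$ is a curve, and its smooth compactification $\overline\cM$ depends only on $(G,R)$. We shall see that the family over $\cM'$ is, locally on $\cM$, independent of the sheet. So any holomorphic map to $\cM$ induces a family locally.

We now put back all points at which the geometry does not really degenerate. Let $p\in\overline\cM$, and consider maps from a disc to $\overline\cM$ which send the centre to $p$ and the rest to $\cM$. Let $e_p$ be the least local degree of such a map for which the induced family on the punctured disc is locally isomorphic to the restriction of a regular family on the whole disc. Put $e_p=\infty$ if there is none. Thus $e_p=1$ for $p\in\cM$. The \emph{conformal manifold} of $(G,R)$ is the orbifold $\{p\mid e_p<\infty\}$, with order $e_p$ at $p$.

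\begin{Theorem}\label{lattice}
Let $G$ be simple. The conformal manifold of $(G,R)$ is the quotient $\mathbb H/\Gamma$ of the upper half plane by a lattice $\Gamma\subset PSL(2,\mathbb R)$. The weak coupling point $j(0)$ is a cusp of $\Gamma$.
\end{Theorem}

\begin{Remarks}
1) The group $\Gamma$ is the S-duality group. The geometry is thus defined on all of $\mathbb H$ and is $\Gamma$-invariant. Copies of the weak coupling limit are dense in the boundary of $\mathbb H$. The instanton series compute the expansions of the modular functions for $\Gamma$ at one cusp.

2) For $G=SL(2)$ a special geometry amounts to an elliptic curve. Then $\Gamma=PSL(2,\ZZ)$, and $\|\cdot\|$ is the Poincar\'e metric, so Theorem~\ref{main}(4) is sharp.

3) The theorems concern the low energy geometry at zero masses. We do not compute $\Gamma$, we do not identify the other cusps with dual theories, and we do not treat half-hypermultiplets.
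\end{Remarks}

\subsection{Relation to previous works}\label{i:prev}
S-duality was proposed by Montonen and Olive \cite{MO}. For $N=2$ theories it was found by Seiberg and Witten \cite{SW} for $SL(2)$. It was extended in \cite{DW,Wi,DP,AS,Ga,NP} and in many other papers. In these works the dependence on the couplings is read off from an explicit family of curves or integrable systems, obtained by a construction adapted to the theory. The classification of Bhardwaj and Tachikawa \cite{BT} records the theories for which such a solution is available. It lists the three theories \eqref{ex} as unsolved.

Nekrasov \cite{Ne} conjectured that instanton counting gives the Seiberg--Witten prepotential. This was proved for $SL(n)$ in \cite{NO,NY}, and for any $G$ without matter in \cite{BE}. The W-algebra description of the theory without matter is the subject of \cite{BFN}. Convergence for unitary quivers is studied in \cite{LF}. All these results concern weak coupling.

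Physicists expect the marginal deformations of an $N=2$ superconformal theory to be the functions of degree two on $B$; see for example \cite{Ce}. Theorem~\ref{main}(3) is a precise form of this. Our norm \eqref{marg} is modelled on the Teichm\"uller norm, for which $B$ is a space of quadratic differentials and $K$ is the area. From this point of view Theorem~\ref{main}(4) is an analog of one inequality in Royden's theorem \cite{Ro}.

\subsection{Sketch of the proof}
There are four steps.

1) Localization on $\cK^d$ shows that $Z$, with any insertions at the origin, satisfies a residue relation. We show that the product which appears in the blowup formula preserves this relation.

2) In the limit $\ve_1,\ve_2\to0$ the product becomes a theta function, whose higher logarithmic derivatives are polynomials on $B$. This gives convergence, and it gives $\cG_q$ as a point in a finite dimensional space of polynomials.

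3) We prove that $\cG_q$ is regular. The bound for $g^{-1}$ follows from polynomiality by a valuative argument. The bound for $K$ follows from an estimate of the Riesz measure of $\log\det g^{-1}$ as $q\to0$.

4) Regularity passes to the Zariski closure of the set of all $\cG_q$. A regular family has at most $|I|$ moduli, so the closure has no more moduli than the instanton family. This gives algebraicity. Hyperbolicity comes from the negativity of $h$ on antiholomorphic forms.

\subsection{Relation to previous works -- technical parts}\label{i:tech}
The relation of instanton counting to stable maps into the affine Grassmannian comes from \cite{Br}, and the Beilinson--Drinfeld Grassmannian is used as in \cite{BFG}. Our localization arguments follow Givental \cite{Gi}. The residue relation goes back to Zamolodchikov \cite{Za}. For $SL(n)$ it was proved, together with its form for the completed partition function, by Sysoeva and Bykov \cite{SB}.

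The blowup formula and its limit are due to Nakajima and Yoshioka \cite{NY}. A version for general $(G,R)$ was proposed in \cite{KKLLS}. The link between blowups, theta functions and contact terms comes from \cite{FS,LNS,MM,EGM}. In rank one, the curve was recovered from the blowup formula in \cite{FS,GNY}. Our Schwarz lemma is proved by the method of Ahlfors \cite{Ah}.

\subsection{Further questions}
The first problem is to determine $\Gamma$ for the theories \eqref{ex}. We expect that $\|\cdot\|$ is complete on the conformal manifold and that every cusp is a weak coupling limit in the sense of \cite{AS}. It would also be interesting to extend the theorems to nonzero masses and to $\ve_1,\ve_2\ne0$.

\subsection{Organization of the paper}
Sections \ref{prelim} and \ref{loc} define and study $Z$. Section \ref{blow} treats the blowup product, and Section \ref{weak} constructs $\cG_q$. Section \ref{reg}, which is independent of these, is about regular families in general. The theorems are proved in Section \ref{proof}.

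\subsection{Some notational conventions}
We choose homogeneous generators $P_\kappa$ of $\CC[\h]^W$, of degrees $\delta_\kappa$. We regard $I$ as a subset of $\{1,\dots,\ell\}$, with $P_i=Q_i$. We put $Q=\sum Q_i$, $q^{Q(\lambda)}=\prod q_i^{Q_i(\lambda)}$ and $\Disc=\prod_{\alpha\in\Phi}\alpha$. The last is a reduced polynomial on $B$.

The character of a representation $R'$ is $R'(a)=\sum e^{w(a)}$. The Euler class of a finite character is $e(\sum n_je^{x_j})=\prod x_j^{n_j}$. We write
\[
\Pi=\Pi(\ve_1,\ve_2)=(1-e^{-\ve_1})^{-1}(1-e^{-\ve_2})^{-1}.
\]

\section{Preliminaries}\label{prelim}

\subsection{The stack $\cK^d$}
Let $X=\PP^1$ and $C=\PP^1$, with coordinates $z$ and $x$. The torus $\TT=T\times\CC^*_z\times\CC^*_x$ acts on their tangent spaces at $0$ with weights $\ve_1$ and $\ve_2$. Let $\oK^d$ be the stack of the following data.

a) A connected nodal curve $\Sigma$ of genus $0$ with a map $\mu\colon\Sigma\to C$ of degree one which is an isomorphism near $\infty$.

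b) A $G$-bundle $\cE$ on $\Sigma\times X$, trivialized on $\infty\times X$ and trivial on $\Sigma\times z$ for general $z$, with $-\int Q_i(\cE)=d_i$.

We impose stability: on a component contracted by $\mu$ and carrying fewer than three nodes, $\cE$ is not a pullback from $X$. Let $\cK^d\subset\oK^d$ be the open substack where $\cE$ is trivial on $\Sigma\times\infty$. Its locus $\Sigma=C$ is the moduli space of framed bundles.

Let $\mathrm{pr}\colon\Sigma\times X\to X$ be the projection and $R'$ a representation. By b), the sheaf $\mathrm{pr}_*\cE_{R'}(-\infty)$ vanishes and $R^1\mathrm{pr}_*\cE_{R'}(-\infty)$ is torsion. So $\cE_{R'}(-\infty)$ has cohomology only in degree one, and this cohomology forms a vector bundle $V_{R'}$ on $\oK^d$. By Riemann--Roch and \eqref{conf}, $V_R$ and $V_\g$ have the same rank.

\subsection{Smoothness and properness}\label{s:smooth}

\begin{Lemma}\label{smooth}
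The stack $\oK^d$ is a smooth separated Deligne--Mumford stack of finite type, in which the locus $\Sigma=C$ is dense. Let $T'\subset\TT$ be a subtorus containing $\CC^*_x$. Then $(\oK^d)^{T'}$ is proper. If $T'$ acts nontrivially on $X$, then $(\cK^d)^{T'}$ is also proper.
\end{Lemma}

\begin{proof}
The stack of pairs $(\Sigma,\mu)$ is smooth, and the locus $\Sigma=C$ is dense in it. As $H^2(\cE_\g(-\infty))=0$, the stack $\oK^d$ is smooth over it, with relative tangent bundle $V_\g$.

Fix a faithful self-dual representation $R_0$ and let $n$ be the rank of $V_{R_0}$. The determinant of $R\,\mathrm{pr}_*\cE_{R_0}(-\infty)$ defines a divisor $D\in S^nX$, whose equation annihilates $R^1\mathrm{pr}_*$. Off $D$, sections extend uniquely from $\infty\times X$, so the framing extends to a trivialization of $\cE_{R_0}$. It is a trivialization of $\cE$ because $GL(R_0)/G$ is affine. By the annihilation property and self-duality,
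\[
R_0\otimes\cO(-D)\subset\cE_{R_0}\subset R_0\otimes\cO(D).
\]
These inclusions define a closed subscheme $\Gr_n$ of the Beilinson--Drinfeld Grassmannian, projective over $S^nX$.

Thus $\oK^d$ is a locally closed substack of the space of one-pointed stable maps to the fibres of $C\times\Gr_n\to S^nX$. The conditions are that the marked point goes to $(\infty,\text{trivial bundle})$, that the divisor of the resulting bundle equals $D$, and that $\mu$ is an isomorphism near $\infty$. Only the last condition is not closed.

At a $\CC^*_x$-fixed point the bundle is trivial on $C\times X$, and the rest of $\Sigma$ is attached at $0\in C$. So this fixed locus is a closed substack of the space of one-pointed stable maps to the fibres of $\Gr_n$, and it is proper. If $T'$ moves $X$, then $(\cK^d)^{T'}$ is a closed substack of its fibre over $D=n\cdot0$.
\end{proof}

\subsection{The partition function}
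Integrals over $\cK^d$ and $\oK^d$ are defined by the fixed point formula for $\TT$. Localizing first with respect to a subtorus $T'$ of codimension one, we get the following rule.
\begin{equation}\label{rule}
\text{If the $T'$-fixed locus is proper, an integral has no pole along $\operatorname{Lie}T'$.}
\end{equation}

Define equivariant classes
\[
N_\kappa=\int_{\Sigma\times X}P_\kappa(\cE),\qquad O_\kappa=P_\kappa(a)+\ve_1\ve_2N_\kappa .
\]
Thus $N_i=-d_i$ for $i\in I$. We introduce a variable $m$, which will be set to zero in Section~\ref{weak}. For a polynomial $p$ we put
\begin{gather*}
Z(a,\tau;\ve_1,\ve_2)=\sum_dq^d\int_{\cK^d}e(V_R\otimes e^m)\exp\Big(\sum\tau_\kappa N_\kappa\Big),\\
Z_p=\sum_dq^d\int_{\cK^d}e(V_R\otimes e^m)\,p(O_1,\dots,O_\ell).
\end{gather*}
These series are $W$-invariant, since $G$ acts on $\cK^d$. The series $Z$ is homogeneous of degree $0$ if $\deg q_i=0$ and $\deg\tau_\kappa=2-\delta_\kappa$.

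\section{Localization}\label{loc}

\subsection{Fixed points}
A $\TT$-fixed point of $\cK^d$ has $D=n\cdot0$, so it is a stable map to the affine Grassmannian $\Gr$. The fixed points of $\Gr$ are indexed by $\lambda\in\Lambda$. We index them so that the torus acts on the fibre at $z=0$ through $b=a+\ve_1\lambda$. The invariant curves through this point are indexed by $\alpha\in\Phi$ and $r\ge1$. Such a curve has tangent weight $r\ve_1-\alpha(b)$, and its other end is $b'=b-r\ve_1\alpha^\vee$.

So a fixed curve $\Sigma$ consists of $C$ and a tree attached at $0$, which we orient away from $C$. A component of the tree is either contracted in $\Gr$ or is an \emph{edge}, that is, an $s$-fold cover of an invariant curve ramified at its ends. An edge $(\alpha,r,s)$ starting at $b$ has degree $rs\,Q_i(\alpha^\vee)$ for $G_i$, and its initial tangent weight is $w=(r\ve_1-\alpha(b))/s$. By localization on its product with $X$, it contributes
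\begin{equation}\label{edge}
\frac{R'(b)-R'(b')}{(1-e^{-\ve_1})(1-e^{w})}\ \text{ to }V_{R'},\qquad
\frac{P_\kappa(b)-P_\kappa(b')}{\ve_1w}\ \text{ to }N_\kappa .
\end{equation}
The other components contribute nothing. The tangent space of $\cK^d$ is the sum of $V_\g$ and the virtual space of deformations of $(\Sigma,\mu)$.

Call a fixed tree $\beta$ which begins with an edge a \emph{branch}. Let $w_\beta=1/v_\beta$ be its initial weight, and let $c_\beta w_\beta$ be its contribution to $Z$ as a one-pointed stable map. These do not involve $\ve_2$. The point $0\in C$ carries no branch, one branch, or a contracted component with $n\ge2$ branches. We use
\[
\int_{\overline M_{0,k}}\prod_i(w_i-\psi_i)^{-1}=\Big(\sum w_i^{-1}\Big)^{k-3}\prod w_i^{-1}.
\]
With $y=1/\ve_2$, the three cases combine to give
\begin{equation}\label{tree}
Z=\sum_{n\ge0}\frac1{n!}\sum_{\beta_1,\dots,\beta_n}c_{\beta_1}\cdots c_{\beta_n}\,y^2\,(y+v_{\beta_1}+\dots+v_{\beta_n})^{n-2}.
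\end{equation}

\subsection{Residues}
For $\alpha\in\Phi$ and $r,s\ge1$ put
\[
\chi=\alpha(a)-r\ve_1-s\ve_2,\qquad a'=a-r\ve_1\alpha^\vee .
\]
On the hyperplane $\chi=0$ the point $a'$ is $W$-conjugate to $a-s\ve_2\alpha^\vee$. So there $(R'(a)-R'(a'))\Pi$ is a finite character. For $R'=\g$ it contains the weight $0$ exactly once, since the roots $\pm\alpha$ contribute $(e^{r\ve_1}-e^{-r\ve_1})(e^{s\ve_2}-e^{-s\ve_2})\Pi$. On $\chi=0$ put
\[
c_{\alpha,r,s}=\frac{e\big(e^m(R(a)-R(a'))\Pi\big)}{e\big((\g(a)-\g(a'))\Pi-1\big)} .
\]

\begin{Definition}
Let $\cL(\ve_1,\ve_2)$ be the space of series $Y=\sum q^dY_d$ with the following properties. Each $Y_d$ is a $W$-invariant rational function of $a$, with coefficients in $\CC(\ve_1,\ve_2)[m]$. Its only poles are simple poles on the hyperplanes $\chi=0$, and
\begin{equation}\label{res}
\chi Y(a)=-q^{rsQ(\alpha^\vee)}c_{\alpha,r,s}\,Y(a')\qquad\text{on }\chi=0 .
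\end{equation}
\end{Definition}

This space is symmetric in $\ve_1$ and $\ve_2$. The terms of lowest order in $q$ of any $Y\in\cL$ have no poles, so they are $W$-invariant polynomials in $a$.

\begin{Proposition}\label{resprop}
We have $Z_p\in\cL(\ve_1,\ve_2)$. The only poles of the coefficients of $Z$ and $Z_p$ are $\ve_1=0$, $\ve_2=0$ and the hyperplanes $\chi=0$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{smooth} and \eqref{rule}, the only pole not involving $\ve_2$ is $\ve_1=0$. By \eqref{tree}, the other poles are $\ve_2=0$ and the simple poles $\ve_2+w_\beta=0$ of the term $n=1$. For a branch beginning with $(\alpha,r,s)$ we have $\ve_2+w_\beta=-\chi/s$.

Let such a branch consist of its first edge, with weight $w$, followed by a possibly empty tree $\Sigma'$. On $\chi=0$ the tangent weight of the edge at its far end is $-w=\ve_2$. Translation in $\Gr$ turns $C\cup\Sigma'$ into a fixed point for the parameter $a'$, and every fixed point arises once in this way.

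Compare the contributions of the two fixed points. The deformation space of $(\Sigma,\mu)$ gains the weights $\ve_2$ and $\ve_2+w$, from the position and the smoothing of the first node. It loses the weights $0$ and $-w$, from the automorphisms of the edge. The deck group has order $s$. By \eqref{edge}, $V_{R'}$ gains $(R'(a)-R'(a'))\Pi$, and the value of $O_\kappa$ is the same at the two points. So the ratio of the contributions has leading term
\[
q^{rsQ(\alpha^\vee)}\frac{c_{\alpha,r,s}}{s(\ve_2+w)}=-q^{rsQ(\alpha^\vee)}\frac{c_{\alpha,r,s}}{\chi}.
\]
Summing over $\Sigma'$ gives \eqref{res}.
\end{proof}

\subsection{The logarithm}

\begin{Proposition}\label{log}
The coefficients of $\FF=\ve_1\ve_2\log Z$, as a series in $q$ and $\tau$, have poles only on the hyperplanes $\chi=0$.
\end{Proposition}

\begin{proof}
We first treat $\ve_2=0$. Define $\upsilon$ by $\upsilon=\sum c_\beta e^{\upsilon v_\beta}$. By Lagrange inversion, replacing $y^2(\cdots)^{n-2}$ by $y(\cdots)^{n-1}$ in \eqref{tree} gives $e^{\upsilon y}$. Write $(\cdots)^{n-1}=(y+\sum v_{\beta_i})(\cdots)^{n-2}$ and use the same formula with $y+v_\beta$ in place of $y$. We get
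\[
Z=e^{\upsilon/\ve_2}\Big(1-\sum_\beta\frac{c_\beta e^{\upsilon v_\beta}}{\ve_2+w_\beta}\Big).
\]
So $\log Z$ has at most a simple pole along $\ve_2=0$.

For $\ve_1=0$, integrate the same class over $\oK^d$, multiplied by the exponential of $c\int_\Sigma Q(\cE|_{z=0})$, where $c$ is a variable. By Lemma~\ref{smooth} and \eqref{rule}, the result is regular along $\ve_1=0$.

The fixed points have $D=n_1\cdot0+n_2\cdot\infty$. Pull back along the \'etale map $(D_1,D_2)\mapsto D_1+D_2$, where $D_1\subset X\setminus\infty$ and $D_2\subset X\setminus0$ are disjoint. This does not change the contributions of these fixed points. Now $\Gr_n$ becomes $\Gr_{n_1}\times\Gr_{n_2}$. Projecting and stabilizing, we get a proper map to the open part of $\bigsqcup\cK^{d_1}\times\cK^{d_2}$ where the divisors are disjoint; in the second factor $z$ is replaced by $1/z$. This map is an isomorphism where $\Sigma=C$, so it is birational.

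The bundle $V_R$ is the pullback of $V_R\oplus V_R$. By localization on $X$, on the fixed locus $N_\kappa$ is the sum of the two classes $N_\kappa$, and $\int_\Sigma Q(\cE|_{z=0})=-\ve_1|d_1|$. So the generating series of our integrals is
\[
Z(qe^{-c\ve_1};\ve_1,\ve_2)\,Z(q;-\ve_1,\ve_2).
\]
Take the logarithm and subtract its value at $c=0$. We find that $(e^{-c|d|\ve_1}-1)(\log Z)_d$ is regular along $\ve_1=0$, as required.
\end{proof}

\section{The blowup product}\label{blow}

\subsection{Definition}
Put $\ve_3=\ve_2-\ve_1$, $\Pi_1=\Pi(\ve_1,\ve_3)$ and $\Pi_2=\Pi(-\ve_3,\ve_2)$. For $n\in\ZZ$ the character $h_n=\Pi-e^{n\ve_1}\Pi_1-e^{n\ve_2}\Pi_2$ is finite of rank $n(n-1)/2$. Explicitly,
\[
h_n=\sum_{\substack{i,j\ge1\\ i+j\le n}}e^{i\ve_1+j\ve_2}\quad(n>0),\qquad
h_n=\sum_{\substack{i,j\ge0\\ i+j<-n}}e^{-i\ve_1-j\ve_2}\quad(n\le0).
\]
For $Y_1\in\cL(\ve_1,\ve_3)$ and $Y_2\in\cL(-\ve_3,\ve_2)$ define
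\begin{gather*}
(Y_1*Y_2)(a)=\sum_{\lambda\in\Lambda}q^{Q(\lambda)}L_\lambda\,Y_1(a+\ve_1\lambda)\,Y_2(a+\ve_2\lambda),\\
L_\lambda=\frac{e\big(\sum_we^{m+w(a)}h_{w(\lambda)}\big)}{e\big(\sum_{\alpha\in\Phi}e^{\alpha(a)}h_{\alpha(\lambda)}\big)} .
\end{gather*}

\begin{Proposition}\label{product}
We have $Y_1*Y_2\in\cL(\ve_1,\ve_2)$.
\end{Proposition}

\subsection{Completed series}
We prove Proposition~\ref{product}. The product is $W$-invariant, and its poles lie on hyperplanes $\alpha(a)=r\ve_1+s\ve_2$ with $r,s\in\ZZ$. The assertion concerns rational functions. So we may specialize to general real numbers $\ve_2<\ve_1<0$ with irrational ratio.

Expand $\Pi$, $\Pi_1$ and $\Pi_2=-e^{-\ve_3}\Pi(\ve_3,\ve_2)$ as series $\sum n_\omega e^{\omega}$ with $\omega\to+\infty$. For a finite combination $\varphi$ of shifts of these series, let $\be(e^x\varphi)$ be the zeta-regularized product $\prod(x+\omega)^{n_\omega}$. It is a product of Barnes double gamma functions and their inverses. It is meromorphic in $x$ with the evident divisor, it is multiplicative in $\varphi$, and it equals $e(e^x\varphi)$ when $\varphi$ is finite. Put
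\[
Y^\natural=q^{-Q(a)/\ve_1\ve_2}\;\frac{\prod_{\alpha\in\Phi}\be(e^{\alpha(a)}\Pi)}{\prod_w\be(e^{m+w(a)}\Pi)}\;Y,
\]
and similarly for the other two pairs of parameters. From the definition of $h_n$ and the identity
\[
\frac{Q_i(a+\ve_1\lambda)}{\ve_1\ve_3}-\frac{Q_i(a+\ve_2\lambda)}{\ve_2\ve_3}=\frac{Q_i(a)}{\ve_1\ve_2}-Q_i(\lambda)
\]
we obtain
\begin{equation}\label{natural}
(Y_1*Y_2)^\natural(a)=\sum_\lambda Y_1^\natural(a+\ve_1\lambda)\,Y_2^\natural(a+\ve_2\lambda).
\end{equation}

Fix a root $\alpha$, a general $a^\perp\in\ker\alpha$ and a general $m$. For $r,s\in\ZZ$ let $Y^\natural[r,s]$ be the germ at $\chi=0$ of
\[
Y^\natural\big(a^\perp+(r\ve_1+s\ve_2+\chi)\alpha^\vee/2\big),
\]
formed with the pair of parameters belonging to $Y$. By $W$-invariance,
\begin{equation}\label{W}
Y^\natural[r,s](\chi)=Y^\natural[-r,-s](-\chi).
\end{equation}
We rewrite \eqref{res} in these terms, using $Q_i(a)-Q_i(a')=rs\ve_1\ve_2Q_i(\alpha^\vee)$ on $\chi=0$.

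\medskip
(A) \emph{For the pairs $(\ve_1,\ve_2)$ and $(\ve_1,\ve_3)$, the conditions on poles and residues along these hyperplanes hold if and only if all $Y^\natural[r,s]$ are regular and $Y^\natural[r,s](0)+Y^\natural[-r,s](0)=0$.}

Indeed, the factor $Y^\natural/Y$ has a simple zero if $rs\ge0$ and $(r,s)\ne(0,0)$, a double zero at $(0,0)$, and is a unit if $rs<0$. For $r,s\ge1$ the vanishing factor is exactly $\chi$. It corresponds to the weight $0$ which is removed in $c_{\alpha,r,s}$, so the stated equality is \eqref{res}. The other cases with $rs\neq0$ follow from \eqref{W}. If $rs=0$, then by \eqref{W} the equality says that $Y^\natural[r,s](0)=0$; at $(0,0)$ this zero is automatically double. This is the same as regularity of $Y$.

\medskip
(B) \emph{If $Y\in\cL(-\ve_3,\ve_2)$, then $Y^\natural[r,s]$ has at most a simple pole, and the residues of $Y^\natural[r,s]$ and $Y^\natural[-r,s]$ add up to zero.}

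Indeed, now $Y^\natural/Y$ has a simple pole if $r\ne0$ and $rs\le0$, and is a unit otherwise. For $r,s\ge1$ the weight $0$ in $c_{\alpha,r,s}$ corresponds to the factor $\chi^{-1}$ at $[-r,s]$, so again the equality is \eqref{res}. For $r=0$ there is no pole. The remaining cases follow from \eqref{W}.

\medskip
Now restrict \eqref{natural} to $[r,s]$, and sum over one coset of $\ZZ\alpha^\vee$ in $\Lambda$. With $k=r+s+\alpha(\lambda)$ we get
\[
S[r,s]=\sum_kY_1^\natural[k,s]\;Y_2^\natural[r,k].
\]
Here $k$ runs over a class modulo $2$, which is the same for $r$ and $-r$. The components along $\ker\alpha$ do not depend on $k$. The sum is finite in each order in $q$. Write
\[
Y_1^\natural[k,s]=A_k+A_k'\chi+\cdots,\qquad Y_2^\natural[r,k]=B_k/\chi+B_k'+\cdots .
\]
By \eqref{W}, $Y_2^\natural[-r,k]=-B_{-k}/\chi+B'_{-k}+\cdots$. So (A) and (B) say that $A_{-k}=-A_k$ and $B_{-k}=B_k$. Hence the residue $\sum A_kB_k$ of $S[r,s]$ vanishes, and
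\[
S[r,s](0)+S[-r,s](0)=\sum_kA_k'(B_k-B_{-k})+\sum_kA_k(B_k'+B'_{-k})=0 .
\]
By (A), this proves Proposition~\ref{product}. \qed

\subsection{The theta function}
By Proposition~\ref{log} we can expand
\[
\FF=F+\ve_1H_1+\ve_2H_2+\cdots
\]
with coefficients in $\CC[a,m,\Disc^{-1}][[q,\tau]]$. Put $H=2H_2-H_1$. From now on $F$ and $H$ denote the values at $\tau=0$, and $F_\kappa$, $F_{\kappa\kappa'}$, $H_\kappa$ denote $\tau$-derivatives at $\tau=0$. Put
\begin{gather*}
u_\kappa=P_\kappa(a)+F_\kappa,\\
\Theta(\xi)=\sum_{\lambda\in\Lambda}q^{Q(\lambda)}\,L_\lambda\big|_{\ve=0}\,\exp\big(-\tfrac12\partial_\lambda^2F+\partial_\lambda H+\xi(\lambda)\big)\qquad(\xi\in\h^*).
\end{gather*}
Here $\partial_\lambda$ is the derivative in $a$. Note that $\Theta=1+O(q)$. We write $d_a$ for the differential in $a$.

\begin{Proposition}\label{theta}
The Taylor coefficients in $t=(t_1,\dots,t_\ell)$ of
\[
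\log\frac{\Theta(\sum t_\kappa d_au_\kappa)}{\Theta(0)}-\frac12\sum t_\kappa t_{\kappa'}F_{\kappa\kappa'}-\sum t_\kappa H_\kappa
\]
belong to $\CC[u,m][[q]]$.
\end{Proposition}

\begin{proof}
Let $\widehat Z(t,y)$ be the $*$-product of the following two series: $Z_p$ with parameters $(\ve_1,\ve_3)$ and $p=\exp\sum(y_\kappa-t_\kappa/\ve_3)O_\kappa$, and $Z_p$ with parameters $(\ve_2,-\ve_3)$ and $p=\exp\sum t_\kappa O_\kappa/\ve_3$. By Propositions~\ref{resprop} and \ref{product}, its Taylor coefficients in $(t,y)$ lie in $\cL(\ve_1,\ve_2)$.

Divide it by $Z(a,0;\ve_1,\ve_3)Z(a,0;\ve_2,-\ve_3)$. With $P_t=\sum t_\kappa P_\kappa$, the term indexed by $\lambda$ becomes $q^{Q(\lambda)}L_\lambda$ times the exponential of
\begin{align*}
&P_y(a+\ve_1\lambda)+\frac{P_t(a+\ve_2\lambda)-P_t(a+\ve_1\lambda)}{\ve_3}\\
&+\frac1{\ve_3}\cdot\frac{\FF(a+\ve_1\lambda,\,\ve_1\ve_3y-\ve_1t;\,\ve_1,\ve_3)-\FF(a,0;\ve_1,\ve_3)}{\ve_1}\\
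&-\frac1{\ve_3}\cdot\frac{\FF(a+\ve_2\lambda,\,-\ve_2t;\,\ve_2,-\ve_3)-\FF(a,0;\ve_2,-\ve_3)}{\ve_2}.
\end{align*}
Let $\cO$ be the local ring of $\CC[a,m,\ve_1,\ve_2]$ at the ideal $(\ve_1,\ve_2)$. The last two large fractions have coefficients in $\cO$, and they agree when $\ve_3=0$. So the whole expression has coefficients in $\cO$. Let $\partial$ be the derivative in $(a,\tau)$ along $(\lambda,-t)$. By Taylor's formula the value at $\ve=0$ is
\[
\sum y_\kappa u_\kappa+\partial_\lambda P_t-\tfrac12\partial^2F+\partial H .
\]
Therefore $\widehat Z(t,y)/\widehat Z(0,0)$ has coefficients in $\cO$. Its value at $\ve=0$ is $e^{\sum y_\kappa u_\kappa}\sigma(t)$, where $\log\sigma(t)$ is the series in the statement.

For a polynomial $p$ put $\widehat Z_p=p(\partial/\partial y)\widehat Z(0,y)|_{y=0}$. It lies in $\cL$ and equals $p(P_1,\dots,P_\ell)+O(q)$. Let $Y$ be a Taylor coefficient of $\widehat Z(t,0)$. The lowest terms of an element of $\cL$ are invariant polynomials. Subtracting them one order at a time, we get
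\[
Y=\sum_dq^d\widehat Z_{p_d},
\]
where the $p_d$ have coefficients in $\CC(\ve_1,\ve_2)[m]$. At each step the remainder divided by $\widehat Z(0,0)$ has coefficients in $\cO$. So $p_d(P)\in\cO$, and the coefficients of $p_d$ are regular at $\ve=0$. Dividing by $\widehat Z(0,0)$ and setting $\ve=0$, we find that the corresponding coefficient of $\sigma$ is $\sum q^dp_d(u)$.
\end{proof}

\section{Weak coupling}\label{weak}

We now set $m=0$. Let $\cR=\CC[[q]][u_1,\dots,u_\ell]$, graded by $\deg u_\kappa=\delta_\kappa$. By homogeneity, the coefficient of $t^n$ in Proposition~\ref{theta} lies in $\cR$ and has degree $\sum n_\kappa(\delta_\kappa-1)$.

\subsection{Normalization}
For $p_1,\dots,p_n\in\cR$ let $\wp(p_1,\dots,p_n)$ be the derivative of $\log\Theta$ at $0$ in the directions $d_ap_1,\dots,d_ap_n$. Let $D_i=q_i\partial/\partial q_i$, taken at fixed $a$. Since $N_i=-d_i$, we have $\partial/\partial\tau_i=-D_i$. Also $\cR$ has no elements of degree one. So Proposition~\ref{theta} gives:
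\begin{itemize}
\item $D_i\cF=-u_i$ and $D_iH=-\wp(u_i)$;
\item $\mathsf D_ip=D_ip+\wp(u_i,p)$ defines a derivation of $\cR$, and $\mathsf D_iu_\kappa=O(q)$;
\item $\wp(p_1,\dots,p_n)\in\cR$ for $n\ge3$.
\end{itemize}

For $i,j\in I$, homogeneity gives $\mathsf D_iu_j=\sum_{k\in I}c_{ij}^k(q)u_k$ with $c_{ij}^k=O(q)$. We look for $A_i=1+O(q)$ in $\CC[[q]]$, and put
\[
D=\sum A_iD_i,\qquad\mathsf D=\sum A_i\mathsf D_i,\qquad\bu=\sum A_iu_i .
\]
The condition $\mathsf D\bu=0$ reads $DA_k+\sum A_iA_jc_{ij}^k=0$. On terms of order $n$ in $q$, the operators $D$ and $\mathsf D$ act as multiplication by $n$, up to terms of higher order. So this equation has a unique solution.

For the same reason there are unique $\tilde q_i=q_ie^{g_i(q)}$ with $g_i(0)=0$ and $D\tilde q_i=\tilde q_i$. There are also unique homogeneous $\tilde u_\kappa=u_\kappa+O(q)$ in $\cR$ with $\mathsf D\tilde u_\kappa=0$. By uniqueness $\bu=\sum_{i\in I}\tilde u_i$.

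Replace $q$, $u$ and $F$ by $\tilde q$, $\tilde u$ and $F+\sum g_iQ_i$, and drop the tildes. This changes neither $\cF$, $\Theta$, $\cR$ nor their formulas. Now $D=\sum q_i\partial/\partial q_i$, and
\begin{equation}\label{system}
Du_\kappa=-\wp(\bu,u_\kappa),\qquad DH=-\wp(\bu),\qquad DF=Q-\bu .
\end{equation}
These equations determine $u$, $H$ and $F$ recursively from the weights of $R$ and $\g$.

\subsection{Convergence}

\begin{Lemma}\label{conv}
Let $\Disc(a_0)\neq0$. The series $u_\kappa$, $H$ and $F$ converge near $(a,q)=(a_0,0)$.
\end{Lemma}

\begin{proof}
Put $Y=(u-P,H)$. The first two equations in \eqref{system} have the form $DY=\Psi(q,a,\partial Y,\partial^2F)$, where $\partial$ denotes derivatives in $a$. The function $\Psi$ is holomorphic near $(0,a_0,0,0)$, because the terms of $\Theta$ are bounded by $|q^{Q(\lambda)}|\,C^{Q(\lambda)}$. It vanishes at $q=0$.

Write $q=sq^0$, with $q^0$ in the unit polydisc, and expand $Y=\sum_{n\ge1}Y_ns^n$ and $F=\sum F_ns^n$. By the third equation, $nF_n$ is minus a sum of components of $Y_n$. On a small polydisc around $a_0$, let $\|\varphi\|_k$ be the supremum of $|\varphi|$ times the $k$th power of the distance to the boundary. These norms decrease with $k$ and satisfy $\|\varphi\varphi'\|_{k+k'}\le\|\varphi\|_k\|\varphi'\|_{k'}$. Cauchy's estimate gives $\|\partial\varphi\|_{k+1}\le e(k+1)\|\varphi\|_k$.

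Put $y_n=n\|Y_n\|_{2n-2}$ and $y=\sum y_ns^n$. Then $\|\partial Y_n\|_{2n}$ and $\|\partial^2F_n\|_{2n}$ are at most $Cy_n$. Every term of $\Psi$ contains a factor $s$. So for a suitable constant $M$, the number $y_n$ is at most the coefficient of $s^n$ in
\[
\frac{Ms}{(1-Ms)(1-My)} .
\]
Thus $y$ is majorized by the solution of $y=Ms/((1-Ms)(1-My))$ with $y(0)=0$, which is holomorphic.
\end{proof}

\subsection{Abelian varieties}\label{s:ab}
Let $a$ range over a compact set on which no root and no nonzero weight of $R$ vanishes, and let $q\in(\CC^*)^I$ be small. Then $a\mapsto u$ is a local isomorphism, close to $a\mapsto P(a)$. From the formula for $L_\lambda$ we get
\[
\Theta(\xi)=\sum_\lambda\exp\big(-\tfrac12\cF''(\lambda,\lambda)+(\xi+\xi_0)(\lambda)\big),
\]
where $\xi_0\in\h^*$ is independent of $\lambda$ and
\begin{equation}\label{tau}
\operatorname{Re}\cF''=\sum_i\big|\log|q_i|\big|\,Q_i''+O(1).
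\end{equation}
So $\Theta$ is a translate of the Riemann theta function of the principally polarized abelian variety
\[
A=\h^*/\big(2\pi\sqrt{-1}\,\Lambda^*+\cF''(\Lambda)\big).
\]
Use the coordinates $t$ defined by $\xi=\sum t_\kappa d_au_\kappa$. The periods of $dt_\kappa$ are then the $u_\kappa$-derivatives of $2\pi\sqrt{-1}\,w(a)$ and of $\partial_\lambda\cF$. These functions are homogeneous of degree one by \eqref{conf}. So \eqref{special} holds.

Let $\cN\to\cN_0$ be the variety of choices of a theta divisor not containing $0$. For a multi-index $n$ with $|n|\ge3$, let $\psi_n=\partial_t^n\log\theta(0)$, where $\theta$ is a theta function with this divisor.

\begin{Lemma}\label{lift}
The $\psi_n$ are regular functions on $\cN$. Finitely many of them define an injective morphism $\psi\colon\cN\to\mathbb A^N$. A morphism from an irreducible variety to $\mathbb A^N$, which maps a Zariski dense set into $\psi(\cN)$, lifts uniquely to a rational map to $\cN$.
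\end{Lemma}

\begin{proof}
The polar part of $\partial_\kappa\partial_{\kappa'}\log\theta$ along the theta divisor can be computed from an algebraic local equation, so it is algebraic. Its class in $H^1(A,\cO)$ vanishes on each fibre. So locally on $\cN$ this function is algebraic up to a function on the base, and its derivatives are algebraic.

If all $\psi_n$ agree at two points, the two theta functions have the same divisor in $\CC^\ell$. The period lattice is the stabilizer of that divisor, so the points coincide. By the Noetherian property of $\cN\times\cN$, finitely many $\psi_n$ suffice. The last assertion holds because an injective dominant morphism is birational in characteristic zero.
\end{proof}

For our $\Theta$, each $\psi_n$ is holomorphic in $(u,q)$ on a product of polydiscs which contains $q=0$ and is independent of $n$. It is also a homogeneous element of $\cR$. Hence it is a homogeneous polynomial $\psi_n(u;q)$ whose coefficients are holomorphic near $q=0$.

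Fix a small $q\in(\CC^*)^I$. By Lemma~\ref{lift}, these polynomials define a $\CC^*$-equivariant rational map $B\dashrightarrow\cN$. It agrees with the analytic construction above wherever both are defined. Its composite with $\cN\to\cN_0$ satisfies \eqref{special}, because this is an algebraic identity. This special geometry is $\cG_q$.

\section{Regular families}\label{reg}

We recall some facts from Hodge theory \cite{De,Sc,St}. Consider a family of principally polarized abelian varieties on the complement of a smooth divisor $x=0$, and let $\omega$ be its bundle of holomorphic one-forms.

(H1) On sectors, the Hodge norm on $H^1$ and a flat norm differ at most by a power of $|\log|x||$.

(H2) After a substitution $x=y^k$ the monodromy is unipotent, and $\omega$ extends to a subbundle $\overline\omega$ of Deligne's canonical extension. The ratio of the Hodge norm to a smooth norm on $\overline\omega$ lies between a positive constant and a power of $|\log|x||$.

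(H3) For algebraic families, $\overline\omega$ is algebraic and is compatible with restriction to transversal subvarieties. Over a curve it consists of the relative logarithmic one-forms on a proper semistable model.

(H4) The bundle $\omega$ is semipositive. So the logarithm of the norm of a holomorphic section of $\omega^*$ or $\det\omega^*$ is plurisubharmonic.

\subsection{Marginal operators}\label{s:marg}
Consider a family over $S$ and a vector field $v$ on $S$. By \eqref{special}, the derivatives of $\eta$ along $B$ span $\omega$, which is Lagrangian. So $f_v$ does not depend on how $v$ is lifted to $B\times S$. It is homogeneous of degree $2$. Differentiating $\langle\eta,\nabla_{\partial/\partial u_\kappa}\eta\rangle=0$ along $v$ gives
\begin{equation}\label{df}
\partial f_v/\partial u_\kappa=\langle dt_\kappa,\nabla_v\eta\rangle .
\end{equation}

\begin{Proposition}\label{marginal}
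Let the family be regular.

\textup{(1)} The function $f_v$ is holomorphic on $B\times S$. Hence it lies in $\mathfrak m$ on each fibre.

\textup{(2)} If $f_v\equiv0$, the flow of $v$ lifts to isomorphisms of the family.
\end{Proposition}

\begin{proof}
Near a general point, the hypersurface $\Delta=0$ is smooth and submersive over $S$. Write it as $x=0$, and choose a local lift $\tilde v$ of $v$ with $\tilde v(x)=0$. Since $K$ is bounded, (H1) shows that the flat components of $\eta$ are $O(|\log|x||^N)$ on sectors. By Cauchy's estimate along the flow of $\tilde v$, the same holds for $\nabla_{\tilde v}\eta$. So the single-valued function $f_v$ has logarithmic growth, and it extends across $x=0$. Hartogs' theorem gives (1).

If $f_v\equiv0$, then \eqref{df} shows that $\nabla_v\eta$ lies in $\omega$, say $\nabla_v\eta=\sum y_\kappa dt_\kappa$. Near a general point of $x=0$ we have $\nabla_{\tilde v}\eta=\sum\tilde y_\kappa dt_\kappa$, where $\tilde y_\kappa-y_\kappa$ is holomorphic. Now $|\tilde y_\kappa|$ is at most the product of the Hodge norms of $\nabla_{\tilde v}\eta$ and of $\partial/\partial t_\kappa$. The first has logarithmic growth. The second is bounded, because $g^{-1}$ is bounded. So $y_\kappa$ extends to $B\times S$, and it is a polynomial of degree $\delta_\kappa$ in $u$.

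The vector field $v-\sum y_\kappa\partial/\partial u_\kappa$ therefore integrates to equivariant automorphisms of $B$. It preserves the periods of $\eta$. By \eqref{special} it preserves the whole geometry.
\end{proof}

\subsection{A Schwarz lemma}\label{s:schwarz}
Consider a regular family over an open subset of $\CC$, with coordinate $\zeta$, and put $f=f_{\partial/\partial\zeta}$. Since $g^{-1}$ is locally bounded, $K$ is bounded below on the unit sphere of $B$, locally uniformly in $\zeta$. So $\|\partial/\partial\zeta\|$ is locally bounded. It is lower semicontinuous. Let $\varrho$ be its upper semicontinuous regularization.

\begin{Lemma}\label{schwarz}
Let $\sigma>0$ be a smooth function with $(\log\sigma)_{\zeta\bar\zeta}=\sigma^2$. Then $\varrho/\sigma$ has no local maximum of value greater than $1$.
\end{Lemma}

\begin{proof}
We begin with a computation at a point of $U$. By \eqref{special}, there is a lift of $\partial/\partial\zeta$ at this point such that $\eta'=\nabla\eta$ is an antiholomorphic form. Take a holomorphic curve in $U$, parametrized by $\zeta$ and tangent to this lift. We have $h(\eta',\eta)=0$ and $h(\eta',\eta')=-\|\eta'\|^2$, where $\|\eta'\|$ is the Hodge norm. By the Cauchy--Schwarz inequality, $4|f|^2=|\langle\eta,\eta'\rangle|^2\le K\|\eta'\|^2$. Hence along the curve, at the given point,
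\begin{equation}\label{curv}
(-\log K)_{\zeta\bar\zeta}=\|\eta'\|^2/K\ge(2|f|/K)^2 .
\end{equation}

Suppose that $\varrho/\sigma$ attains its maximum $e^M>1$ on a small closed disc at the centre $\zeta_0$. Let $N$ be the degree of $\Delta$. For $c,\epsilon>0$ consider the $\CC^*$-invariant function
\[
\Psi=\log\frac{2|f|}{K\sigma}-c|\zeta-\zeta_0|^2+\epsilon\log\frac{|\Delta|}{K^{N/2}} .
\]
The last term is at most $C\epsilon$, and it tends to $-\infty$ along $\Delta=0$. So $\Psi$ attains its maximum at a point of $U$.

Fix $c$ and let $\epsilon\to0$. The maximum tends to $M$. So for small $\epsilon$ it is attained over the interior of the disc, at a point where $2|f|/K\ge(e^M-o(1))\sigma$. Along the curve through this point, \eqref{curv} gives
\[
0\ge\Psi_{\zeta\bar\zeta}\ge(2|f|/K)^2-\sigma^2-c .
\]
This is impossible if $c<(e^{2M}-1)\min\sigma^2$.
\end{proof}

Suppose now that the family is defined near the closed disc $|\zeta|\le r$. Take $\sigma=r/(r^2-|\zeta|^2)$. Then $\varrho/\sigma$ tends to $0$ at the boundary, so it attains its maximum inside. Therefore
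\begin{equation}\label{ahlfors}
\varrho\le\frac r{r^2-|\zeta|^2}.
\end{equation}
Together with Proposition~\ref{marginal}(2), this proves the assertions of Theorem~\ref{main}(4) about regular families.

\subsection{A criterion for regularity}
Consider an algebraic family over an irreducible base $S$. Let $\mathcal D$ be a component of $\Delta=0$, with local equation $x$. We consider two conditions at its general point.

(a) The sections $\partial/\partial t_\kappa$ of $\omega^*$ are regular sections of $\overline\omega^*$.

(b) The order $\nu\in\mathbb Q$ of the pole of $dt_1\wedge\dots\wedge dt_\ell$ in $\det\overline\omega$, measured in $x$, is less than $1$.

\begin{Lemma}\label{crit}
Suppose that \textup{(a)} and \textup{(b)} hold, along all components, for the fibres over a Zariski dense subset of $S$. Then the family is regular over a Zariski open subset of $S$.
\end{Lemma}

\begin{proof}
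Shrink $S$ so that all components dominate it. By (H3), the orders of algebraic sections along $\mathcal D$ can be computed on a general fibre. So (a) and (b) hold for the family.

By (a) and (H2), $g^{-1}$ is bounded near the smooth points of $\Delta=0$. Its diagonal entries are plurisubharmonic by (H4). So they extend across the remaining set, which has codimension at least two, and $g^{-1}$ is locally bounded.

By (a) and Cramer's rule, each $dt_\kappa$ has a pole of order at most $\nu$. Take a smooth point of $\Delta=0$ at which it is transversal to the fibre, and choose $\partial/\partial x$ along $B$. By \eqref{special}, (H1) and (H2), the flat components of $\nabla_{\partial/\partial x}\eta$ are $O(|x|^{-\nu}|\log|x||^N)$. This is integrable by (b). So the flat components of $\eta$ are bounded on sectors, and $K$ is bounded near the point.

Shrink $S$ so that the remaining points have codimension at least two in each fibre. On each fibre $K$ is plurisubharmonic, so it extends plurisubharmonically to $B$. Given any point of $B\times S$, choose a disc in its fibre, centred at the point, whose boundary misses $\Delta=0$. The maximum principle on nearby discs bounds $K$ near the point.
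\end{proof}

\section{Proof of the main results}\label{proof}

\subsection{Regularity at weak coupling}

\begin{Proposition}\label{regular}
For all small $q\in(\CC^*)^I$, the geometry $\cG_q$ satisfies \textup{(a)} and \textup{(b)} along every $\CC^*$-invariant prime divisor $\mathcal D\subset B$.
\end{Proposition}

\begin{proof}
(a) Restrict to a line transversal to $\mathcal D$ at a general point. After a ramified base change we have a curve with local parameter $y$ and function field $\mathbb K$, and an abelian variety $A$ over $\mathbb K$ with a proper semistable model.

The derivatives of $\log\theta$ of order at least $3$ separate the points of $A$ outside the theta divisor, by the argument of Lemma~\ref{lift}. So they generate the function field $\mathbb K(A)$. Their Taylor coefficients at $0$ are, up to factorials, the $\psi_n$. These are polynomials on $B$, so they lie in $\CC[[y]]$. Hence Taylor expansion embeds $\mathbb K(A)$ into the fraction field of $\CC[[y,t]]$.

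Let $\mathrm{val}$ be the valuation on $\mathbb K(A)$ given by the order in $y$. For every $\varphi\ne0$ we have
\[
\mathrm{val}\big(\varphi^{-1}\partial\varphi/\partial t_\kappa\big)\ge0 .
\]
The valuation has a centre on the proper model. By (H3), near this centre a section of $\overline\omega$ has the form $\sum\varphi_j'\,d\log\varphi_j$, with $\varphi'_j$ regular. So its value on $\partial/\partial t_\kappa$, which lies in $\mathbb K$, has nonnegative valuation. This is (a).

(b) Put $\phi_q=\log\det g^{-1}$. By (a), (H2) and (H4), it extends to a plurisubharmonic function on $B$. Moreover, if $x$ is the polynomial defining $\mathcal D$, then $\phi_q-2\nu\log|x|$ is still plurisubharmonic. If $\ell=1$, homogeneity gives $\phi_q=\log|u|+\mathrm{const}$, so $\nu=1/2$. We assume $\ell\ge2$.

In the region of \S\ref{s:ab} we have, up to a constant,
\[
\phi_q=\log\big|\det(\partial u/\partial a)\big|^2-\log\det\operatorname{Re}\cF'' .
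\]
The square of $\det(\partial P/\partial a)$ is a constant multiple of $\Disc$. So by \eqref{tau} there are constants $c_q$ such that
\begin{equation}\label{limit}
\phi_q+c_q\longrightarrow\log|\Disc|\qquad(q\to0).
\end{equation}
The convergence is uniform on compact sets which avoid the \emph{walls}, that is, the images of the hyperplanes of roots and of nonzero weights of $R$.

Choose a general equivariant polynomial map $\iota\colon\CC^2\to B$, whose components are forms of degrees $\delta_\kappa$. Then $\iota^{-1}(0)=0$, and only finitely many points of $\PP^1$ map to the walls. As $\Disc$ is reduced, $\Disc\circ\,\iota$ has simple zeros on $\PP^1$. On the charts of $\PP^1$ the function $\phi_q\circ\iota$ is subharmonic. We normalize Riesz measures so that $\log|\zeta|$ has mass $1$.

Cover $\PP^1$ by finitely many open discs. We arrange that each closed disc contains at most one zero of $\Disc\circ\,\iota$, and that a thin closed annulus around its boundary misses the walls. The mass in a disc is at most the slope of the circular means, as a function of the logarithm of the radius, across the outer half of this annulus. By \eqref{limit} the slope tends to $0$ or $1$. So for small $q$ every point of $\PP^1$ has mass less than $2$.

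On the other hand, $x\circ\iota$ is a form of positive degree, so it vanishes at some point of $\PP^1$. The mass of that point is at least $2\nu$. Hence $\nu<1$. The bound on $q$ does not depend on $\mathcal D$.
\end{proof}

Lemma~\ref{crit}, with $S$ a point, shows that $\cG_q$ is regular. Together with Section~\ref{weak}, this proves Theorem~\ref{main}(1).

\subsection{The number of moduli}\label{s:mod}
Consider any regular algebraic family over an irreducible base $\cZ^\circ$. The equivariant automorphisms of $B$ form an algebraic group. So the set of isomorphisms between fibres is constructible, and so is the relation of being isomorphic.

A constructible equivalence relation is given by the fibres of a constructible map \cite{Po}. After shrinking $\cZ^\circ$, the isomorphism classes are therefore the fibres of a smooth surjective morphism $\pi\colon\cZ^\circ\to\cM$ onto a smooth quasi-projective variety. Shrinking $\cM$, we can choose a subvariety $\cM'\subset\cZ^\circ$ which is finite \'etale over $\cM$. It carries a regular algebraic family.

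The set of isomorphisms maps onto $\cM'\times_\cM\cM'$, so it has local holomorphic sections over a dense Zariski open subset. Shrinking $\cM$ again, we may assume that the family over $\cM'$ is locally independent of the sheet. In particular $\|\cdot\|$ descends to $\cM$. The same argument applies to $\cZ^\circ\times_\cM\cM'$. It shows that, over a Zariski open subset of $\cZ^\circ$, the original family is locally induced by $\pi$.

Suppose that $v\mapsto f_v$ had a kernel at the general point of $\cM'$. Then Proposition~\ref{marginal}(2) would give a curve in $\cM'$ with isomorphic fibres, which is impossible. So after shrinking, $v\mapsto f_v$ embeds every tangent space of $\cM'$ into $\mathfrak m$. In particular,
\begin{equation}\label{bound}
\dim\cM\le|I| .
\end{equation}

\subsection{Algebraicity}
The polynomials $\psi_n(\,\cdot\,;q)$, for the finitely many $n$ of Lemma~\ref{lift}, define a holomorphic map from a polydisc around $q=0$ to a finite dimensional space of homogeneous polynomials. Let $\cZ$ be the Zariski closure of its image. It is irreducible.

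By Lemma~\ref{lift} we get a $\CC^*$-equivariant rational map $B\times\cZ\dashrightarrow\cN\to\cN_0$. It satisfies \eqref{special} on a Zariski dense set, hence everywhere. So it is an algebraic family over a smooth Zariski open subset $\cZ^\circ\subset\cZ$. The fibres $\cG_q$ are Zariski dense in it. By Proposition~\ref{regular} and Lemma~\ref{crit}, we may assume that the family is regular.

Apply \S\ref{s:mod}, and let $j$ be the composite of the map from the polydisc to $\cZ$ with $\pi$. It is meromorphic. Outside a proper analytic subset, the family $\{\cG_q\}$ is locally induced by $j$.

For this family the periods of $\eta$ are $(2\pi\sqrt{-1}\,a,\ d_a\cF)$. Differentiate them at fixed $a$. Since $D_i\cF$ is homogeneous of degree two, we get
\begin{equation}\label{matone}
f_{D_i}=\pm2\pi\sqrt{-1}\,D_i\cF=\mp2\pi\sqrt{-1}\,\big(Q_i(a)+O(q)\big),
\end{equation}
where $D_i=q_i\partial/\partial q_i$. These $|I|$ functions are linearly independent for small $q$. As $v\mapsto f_v$ factors through the differential of $j$, this differential has rank $|I|$ at a general point.

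By \eqref{bound} we conclude that $\dim\cM=|I|$, that $j$ is generically a local isomorphism, and that $v\mapsto f_v$ is an isomorphism on $\cM'$. This proves Theorem~\ref{main}(2) and (3).

A holomorphic disc in $\cM$ lifts to $\cM'$, and it induces a regular family. So by \eqref{ahlfors} the Kobayashi--Royden metric of $\cM$ dominates $\|\cdot\|$. The latter is lower semicontinuous and positive on nonzero vectors. Hence $\cM$ is Kobayashi hyperbolic, and Theorem~\ref{main} is proved. \qed

\subsection{One coupling}
We prove Theorem~\ref{lattice}. Now $j$ is a nonconstant holomorphic map from a disc to $\overline\cM$.

Evaluate \eqref{marg} at a fixed general $a$. By \eqref{matone} and \eqref{tau},
\[
\|q\,\partial/\partial q\|\ge\frac c{\big|\log|q|\big|}
\]
for some $c>0$. So every path tending to $j(0)$ has infinite length. If $e_p<\infty$, the norm is bounded in an orbifold chart at $p$, so $p$ is at finite distance. Hence $e_{j(0)}=\infty$.

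The conformal manifold is thus a noncompact orbifold, obtained from a compact curve by removing finitely many points and marking finitely many others. Its universal orbifold cover is $\CC$ or $\mathbb H$.

Suppose that it is $\CC$, with coordinate $\zeta$. Pull back the norm from $\cM$, and let $\varrho$ be the upper semicontinuous regularization of the length of $\partial/\partial\zeta$. By the definition of $e_p$, near each point of $\CC$ this is the function $\varrho$ of a regular family. Lemma~\ref{schwarz} is local, so it applies to $\varrho$. Thus \eqref{ahlfors} holds for every $r$, and $\varrho=0$. This contradicts Theorem~\ref{main}(3).

So the cover is $\mathbb H$, and the conformal manifold is $\mathbb H/\Gamma$ for a Fuchsian group $\Gamma$. A hyperbolic orbifold of finite conformal type has finite area, and its punctures are cusps. Hence $\Gamma$ is a lattice and $j(0)$ is one of its cusps. \qed

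\end{document}
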